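\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ch}{\mu_{\mathrm{Ch}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\df}{\operatorname{def}}

\title{GIT stability of the syzygies of smooth curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
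\maketitle

Let $C$ be a smooth curve of genus $g\geq 2$, embedded by a complete linear system of degree $d\geq 2g+1$. By theorems of Mumford \cite{Mum} and Gieseker \cite{Gies}, its Chow point is stable, and so are its Hilbert points of large degree. Swinarski \cite{Sw} carried Gieseker's method over to curves with weighted marked points, and pointed to the need for stability results that are not asymptotic.

A Hilbert point records the equations of a curve. One can also record the relations among the equations, the relations among those, and so on. The GIT problem for these \emph{syzygy points} goes back to Green \cite[Problem 5.21]{Gr}, and Keel and Farkas proposed it as a source of new birational models of $\overline{M}_g$. It was set up for canonical curves by Deopurkar, Fedorchuk and Swinarski \cite{DFS}. Fedorchuk \cite{Fed} then defined $(p,q)$-syzygy points in general and asked when they are semistable. The case $p=0$ is that of Hilbert points; see \cite{AFS} and \cite{FJ}. For $p\geq 1$, the published results on curves that I know of treat curves with large symmetry groups, the first syzygy point of a general canonical curve of odd genus \cite{DFS}, and canonical curves of low genus \cite{Fed}.

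In this paper I determine, for every $g\geq 2$ and $d\geq 2g+1$, exactly which syzygy points in the range of Green's theorem are stable for \emph{all} smooth curves. The result holds in every characteristic. It comes from a sharp inequality, valid for each one-parameter subgroup (1-PS), between the weight of a syzygy point and the weight of the Chow point.

\section*{Introduction}

Put $r=d-g$. Let $q\geq 2$ and $0\leq p\leq r$. If $q=2$, assume also that $d\geq 2g+1+p$, which is the hypothesis of Green's theorem on linear syzygies. Call such a pair $(p,q)$ \emph{admissible}. Define
\begin{equation}\label{ab}
\begin{aligned}
a&=\binom{r-2}{p}+(q-2)\binom{r-1}{p}+\binom{q-1}{2}\binom{r}{p},\\
b&=\binom{r-1}{p}+(q-2)\binom{r}{p},\qquad\qquad
\theta=\frac{g(d-g+1)}{d(d-2g)}.
\end{aligned}
\end{equation}
The main result, Theorem \ref{main}, says that for every smooth curve and every 1-PS,
\[
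\text{weight of the $(p,q)$-syzygy point}\ \geq\ (a-\theta b)\cdot\text{Chow weight},
\]
and that equality occurs for a hyperelliptic curve. So all smooth curves have stable $(p,q)$-syzygy point if and only if $a>\theta b$.

The most important case is $q=2$, where the syzygy point is the space $K_{p+1,1}$ of linear syzygies of order $p$ among the quadrics containing $C$. The condition then reads
\begin{equation}\label{linear}
(d-2g-1-p)\,d\,(d-2g)>g^3-g.
\end{equation}
Thus, as soon as $d(d-2g)>g^3-g$, stability holds at every step of Green's theorem except the last. For pluricanonical curves, the condition $a>\theta b$ says that the linearization has slope greater than $8+4/g$, the slope of the Cornalba--Harris divisor \cite{CH}. The syzygies of bicanonical curves therefore give GIT compactifications of $M_g$ with slopes spread through the interval $(8+4/g,\,37/4)$. No Hilbert point has its slope in this interval.

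Gieseker's method estimates the dimensions of the stages of a filtration, and this is hard to do for syzygies. I follow Mumford instead and regard a 1-PS as a degeneration of $C$ over a discrete valuation ring. The weight of the syzygy point is then an Euler characteristic, which is easy to compute, minus an error term, which I call the \emph{defect}. Roughly speaking, the defect measures how badly Green's theorem fails in the limit. The limit can be arbitrarily degenerate, so we need a quantitative form of Green's theorem. The use of kernel bundles and of auxiliary points of the curve for this purpose is modelled on Green and Lazarsfeld \cite{GL}.

There are three main steps.
\begin{itemize}
\item The defects of all the syzygy points are controlled by the length of one module, which belongs to the last step of Green's theorem (Lemma \ref{reduction}).
\item Evaluation at $r+1$ points bounds this length by the order of a \emph{square} determinant, which can be computed exactly (Lemma \ref{square}).
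\item For well chosen points, Clifford's theorem and a rounding argument bound the determinant by the Chow weight, with no loss (Lemmas \ref{clifford} and \ref{rounding}).
\end{itemize}

The paper is organized as follows. Section \ref{setup} sets up the GIT problem, and Section \ref{surface} defines the defect. Section \ref{example} works out the example that dictates the answer. The three steps occupy Sections \ref{onemodule}--\ref{depths}. Section \ref{together} proves the theorem and applies it to $M_g$, and Section \ref{remarks} contains some additional remarks.

We work over an algebraically closed field $\Bbbk$ of any characteristic. Throughout, $C$ is a smooth connected projective curve of genus $g\geq 2$, $L$ is a line bundle of degree $d\geq 2g+1$, and $V=H^0(C,L)$ has dimension $n=r+1$.

\section{The GIT setup}\label{setup}

\subsection{Syzygy points}
Let $M$ be the kernel of $V\otimes\cO_C\to L$. Consider the kernels of the Koszul differentials
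\begin{align*}
S_{p,q}&=\ker\bigl(\Lambda^pV\otimes\Sym^qV\to\Lambda^{p-1}V\otimes\Sym^{q+1}V\bigr),\\
Z_{p,q}&=\ker\bigl(\Lambda^pV\otimes H^0(L^q)\to\Lambda^{p-1}V\otimes H^0(L^{q+1})\bigr)=H^0(\Lambda^pM\otimes L^q).
\end{align*}
There are natural maps
\begin{equation}\label{surj}
\Lambda^{p+1}V\otimes\Sym^{q-1}V\longrightarrow S_{p,q}\longrightarrow Z_{p,q}.
\end{equation}
The first is always surjective. Green's theorem (\cite[Theorem 4.a.1]{Gr}, \cite{GL}) says that $C$ is projectively normal and that the second map is surjective for admissible $(p,q)$.

\begin{definition}[\cite{DFS}, \cite{Fed}]
The $(p,q)$-\emph{syzygy point} of $(C,L)$ is the quotient $S_{p,q}\to Z_{p,q}$, regarded as a point of a Grassmannian. Stability refers to the action of $SL(V)$ and the Pl\"ucker linearization.
\end{definition}

For $p=0$ this is the $q^{th}$ Hilbert point. For $q=2$ the kernel of the quotient map is the Koszul cohomology group $K_{p+1,1}(C,L)$.

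\subsection{The numerical criterion}
Let $\lambda$ be a nontrivial 1-PS of $SL(V)$, diagonal in a basis $e_1,\ldots,e_n$. Subtract the least weight from all the weights, so that they become integers $\rho_i\geq 0$ with minimum $0$. Write $\rho=\sum\rho_i$.

Put $R=\Bbbk[[t]]$, and write $\ell$ for the length of an $R$-module. If $Z$ is a finite-dimensional vector space over $\Bbbk$ and $\cZ\subset Z\otimes R$ is a submodule of full rank, write $[\cZ]=\ell(Z\otimes R/\cZ)$. Set
\[
\cV=\bigoplus R\,t^{\rho_i}e_i,
\]
and let $\cZ_{p,q}\subset Z_{p,q}\otimes R$ be the image of $\Lambda^{p+1}\cV\otimes\Sym^{q-1}\cV$ under (\ref{surj}). Taking maximal minors shows that $[\cZ_{p,q}]$ is the least total weight of a set of monomials mapping to a basis of $Z_{p,q}$. So the Hilbert--Mumford criterion says that the syzygy point is stable (respectively semistable) if and only if
\[
\mu_{p,q}(\lambda):=\frac{(p+q)\rho}{n}\dim Z_{p,q}-[\cZ_{p,q}]
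\]
is positive (respectively nonnegative) for all $\lambda$.

Let $\cI$ be the base ideal of $\cV$ on $C_R=C\times\operatorname{Spec}R$. It defines a finite scheme. Let $e(\cI)$ be the sum of its Hilbert--Samuel multiplicities, and put
\[
\Ch(\lambda)=\frac{2d\rho}{n}-e(\cI).
\]

\begin{theorem}[Mumford {\cite[Theorems 2.9 and 4.15]{Mum}}]\label{mumford}
The number $\Ch(\lambda)$ is the Hilbert--Mumford weight of the Chow point of $C$. It is positive for every nontrivial $\lambda$.
\end{theorem}

Both $\mu_{p,q}$ and $\Ch$ are homogeneous in the $\rho_i$. In comparing them we may therefore multiply all the weights by a positive integer.

\section{The surface attached to a 1-PS}\label{surface}

\subsection{The multiplicities $T_{P,j}$}
As in \cite{Mum}, \cite{Sw} and \cite{LW}, we study the base locus one point at a time. Let $P$ run over the base points of the span of the $e_i$ of weight $0$. For real $c\geq 0$ put
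\[
\phi_P(c)=\min_i\,(\rho_i+c\ord_Pe_i).
\]
This function is concave, piecewise linear and eventually constant, and $\phi_P(0)=0$. Scale the weights so that its breakpoints are integers, and define
\[
T_{P,j}=\phi_P(j)-\phi_P(j-1)\qquad(j\geq1).
\]
These integers decrease weakly to $0$ as $j$ grows. Since $T_{P,1}$ is the multiplicity of $P$ in the base locus,
\begin{equation}\label{sumT}
\sum_PT_{P,1}\leq d.
\end{equation}
An expression such as $\sum T^2$ will always mean a sum over all pairs $(P,j)$.

Blow up $C_R$ at the point $P$ of the special fibre. Then blow up the point where the strict transform of $P\times\operatorname{Spec}R$ meets the new special fibre, and continue, making one blowup for each $j$ with $T_{P,j}>0$. Doing this for all $P$ gives a regular surface $\pi:\cX\to C_R$. If $z$ is a local parameter at $P$, the $j^{th}$ exceptional curve $E_{P,j}$ has $\ord t=1$ and $\ord z=j$.

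Near $P$ the ideal $\cI$ is generated by monomials in $t$ and $z$, and on each interval $[j,j+1]$ a single monomial computes $\phi_P$. Hence $\cI\cO_\cX=\cO_\cX(-D)$, where
\[
D=\sum\phi_P(j)E_{P,j}=\sum T_{P,j}E^*_{P,j}
\]
and $E^*_{P,j}$ denotes the total transform of the $j^{th}$ exceptional curve. The $E^*_{P,j}$ are mutually orthogonal of self-intersection $-1$, and their sum is the relative canonical divisor of $\pi$. Therefore
\begin{equation}\label{eI}
e(\cI)=\sum T^2,\qquad \chi(\cO_{sD})=\sum\binom{sT+1}{2}\quad(s\geq 1).
\end{equation}
The line bundle $\cL=\pi^*L(-D)$ is generated by $\cV$. Note that $H^2$ of a coherent sheaf on $\cX$ vanishes, and that
\[
\cH:=H^1(\cX,\cO)=H^0(C,\omega)^\vee\otimes R.
\]
We write $h^1$ for the length of $H^1$ on $\cX$.

\subsection{A pencil}
Let $\cM$ be the kernel of $\cV\otimes\cO\to\cL$, and put $\cE_{p,q}=\Lambda^p\cM\otimes\cL^q$. The Koszul complex breaks into exact sequences
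\begin{equation}\label{koszul}
0\to\cE_{p,q}\to\Lambda^p\cV\otimes\cL^q\to\cE_{p-1,q+1}\to0.
\end{equation}
In particular $\cZ_{p,q}\subset H^0(\cE_{p,q})\subset Z_{p,q}\otimes R$.

Two general elements $v,v'\in\cV$ have no common zero on the special fibre of $\cX$, so they generate $\cL$. They span a direct summand $U$ of $\cV$. Put $\cW=\cV/U$, a free module of rank $r-1$. The kernel of $U\otimes\cO\to\cL$ is $\cL^{-1}$, so we have an exact sequence
\begin{equation}\label{pencil}
0\to\cL^{-1}\to\cM\to\cW\otimes\cO\to0.
\end{equation}
Taking exterior powers and twisting gives
\begin{equation}\label{pencilp}
0\to\Lambda^{p-1}\cW\otimes\cL^{q-1}\to\cE_{p,q}\to\Lambda^p\cW\otimes\cL^q\to0.
\end{equation}
Since $L$ is nonspecial, it follows that $h^1(\cE_{p,q})$ is finite for $q\geq2$.

\subsection{The defect}
\begin{definition}
Let $\cE$ be a vector bundle on $\cX$ with $h^1(\cE)$ finite. The \emph{defect} of a submodule $\cZ\subset H^0(\cE)$ is
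\[
\df\cZ=\ell\bigl(H^0(\cE)/\cZ\bigr)-h^1(\cE).
\]
We write $\Delta$ for the defect of $\cV\subset H^0(\cL)$.
\end{definition}

\begin{lemma}\label{euler}
We have $\Delta=\rho-\sum\binom{T+1}{2}$. For admissible $(p,q)$,
\[
\mu_{p,q}=a\,\Ch+\Bigl(b+\binom rp\Bigr)\Delta-\df\cZ_{p,q}.
\]
\end{lemma}

\begin{proof}
For the bundles $\Lambda^i\cV\otimes\cL^s$ with $s\geq1$, and $\cE_{i,s}$ with $s\geq 2$, put
\[
x(\cE)=\frac{(i+s)\rho}{n}\rk H^0(\cE)-[H^0(\cE)]-h^1(\cE).
\]
Then $\mu_{p,q}=x(\cE_{p,q})-\df\cZ_{p,q}$ and $x(\cL)=\Delta$.

The sequence $0\to\cL^s\to\pi^*L^s\to\cO_{sD}\to0$ gives
\begin{equation}\label{chiL}
[H^0(\cL^s)]+h^1(\cL^s)=\sum\binom{sT+1}{2}.
\end{equation}
The case $s=1$ is the formula for $\Delta$. Moreover $x(\cL^s)$ is a polynomial of degree two in $s$, with no constant term and with leading coefficient $\Ch/2$. Thus $x(\cL^s)=\binom s2\Ch+s\Delta$.

Since $[\Lambda^i\cV]=\binom ni i\rho/n$, we have $x(\Lambda^i\cV\otimes\cL^s)=\binom ni x(\cL^s)$. By the long exact sequence, $x$ is additive on (\ref{koszul}) for $q\geq2$. Hence
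\[
x(\cE_{p,q})=\sum_{i\geq0}(-1)^i\binom{n}{p-i}\Bigl(\binom{q+i}{2}\Ch+(q+i)\Delta\Bigr).
\]
Expanding $(1+u)^n/(1+u)^{s+1}$ gives $\sum_i(-1)^i\binom n{p-i}\binom{i+s}{s}=\binom{r-s}{p}$. Also $\binom{q+i}2=\binom{i+2}2+(q-2)(i+1)+\binom{q-1}2$. It follows that
\begin{equation}\label{sums}
\sum_i(-1)^i\binom n{p-i}\binom{q+i}2=a,\qquad
\sum_i(-1)^i\binom n{p-i}(q+i-1)=b,
\end{equation}
and that the coefficient of $\Delta$ is $b+\binom rp$.
\end{proof}

\section{The example that sets the threshold}\label{example}

Let $C$ be hyperelliptic, let $P$ be a ramification point of the double cover, and let $L=\cO(dP)$. The gaps at $P$ are $1,3,\ldots,2g-1$, and their sum is $g^2$. For each nongap $h$ choose a function $f_h$ with polar divisor $hP$. The $f_h$ with $h\leq d$ form a basis of $V$. Let $\lambda$ give $f_h$ the weight $h$; this is a 1-PS of $SL(V)$ after a shift and a rescaling.

\begin{lemma}\label{sharp}
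For this $\lambda$ and every admissible $(p,q)$ we have $\mu_{p,q}\leq(a-\theta b)\Ch$.
\end{lemma}

\begin{proof}
As a section of $L$, the function $f_h$ vanishes to order $d-h$ at $P$. So $\phi_P(c)=d\min(c,1)$, the surface $\cX$ is a single blowup, and $T_{P,1}=d$. The module $H^0(\cL^s)$ consists of the sections of $L^s$ on $C_R$ with multiplicity at least $sd$ at $P$. It has the basis $t^hf_h$ with $h\leq sd$. Thus $H^0(\cL)=\cV$ and $[H^0(\cL^s)]=\binom{sd+1}{2}-g^2$. By (\ref{chiL}), $h^1(\cL^s)=g^2$ for all $s\geq1$, and so $\Delta=-g^2$.

Sequence (\ref{pencilp}) gives $\df\cZ_{p,q}\geq-h^1(\cE_{p,q})\geq-\binom rpg^2$. Lemma \ref{euler} now gives $\mu_{p,q}\leq a\Ch-bg^2$. Finally,
\[
\Ch=\frac{2d}{n}\Bigl(\binom{d+1}2-g^2\Bigr)-d^2=\frac{gd(d-2g)}{n},
\]
so $g^2=\theta\Ch$.
\end{proof}

We now return to an arbitrary curve and 1-PS, and prove the opposite inequality.

\section{Reducing all the defects to one module}\label{onemodule}

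\subsection{The modules $N_k$}
Put $\cQ=\cM^\vee$. For $1\leq k\leq r-1$, the dual of (\ref{pencil}) gives
\begin{equation}\label{Qk}
0\to\Lambda^k\cW^\vee\otimes\cO\to\Lambda^k\cQ\to\Lambda^{k-1}\cW^\vee\otimes\cL\to0.
\end{equation}
Let $\partial:H^0(\cL)\to\cW^\vee\otimes\cH$ be the connecting map for $k=1$. For general $k$ the connecting map is $\xi\otimes s\mapsto\xi\wedge\partial s$, up to sign. Define
\[
N_k=\operatorname{coker}\bigl(\Lambda^{k-1}\cW^\vee\otimes\cV\to\Lambda^k\cW^\vee\otimes\cH\bigr),
\qquad
\eta=\ell(N_g)\Big/\binom{r-1}{g}.
\]
We will see in Section \ref{bounding} that $\eta$ is finite. The next lemma is a version of the local LYM inequality for families of sets.

\begin{lemma}\label{monotone}
For $g\leq k\leq r-1$ we have $\ell(N_k)\leq\binom{r-1}{k}\eta$.
\end{lemma}

\begin{proof}
The images of the connecting maps form a graded submodule $S$ of $\Lambda\cW^\vee\otimes\cH$ over the exterior algebra $\Lambda\cW^\vee$. Choose a basis $w_1,\ldots,w_{r-1}$ of $\cW^\vee$, and order the monomials $w_J$ by $\sum_{j\in J}2^j$. Let $S_J\subset\cH$ be the module of coefficients of $w_J$ in those elements of $S$ of degree $|J|$ which involve no larger monomial. Then $\ell(N_k)=\sum_{|J|=k}\ell(\cH/S_J)$.

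Multiplication by $w_j$ shows that $S_J\subset S_{J\cup\{j\}}$ for $j\notin J$. Summing over all such pairs $(J,j)$ gives $(k+1)\ell(N_{k+1})\leq(r-1-k)\ell(N_k)$. So $\ell(N_k)/\binom{r-1}k$ decreases weakly with $k$.
\end{proof}

\subsection{The reduction}
\begin{lemma}\label{reduction}
For every admissible $(p,q)$,
\begin{equation}\label{defbound}
\df\cZ_{p,q}\leq\Bigl(b+\binom rp\Bigr)\Delta+b\eta.
\end{equation}
Consequently $\mu_{p,q}\geq a\Ch-b\eta$.
\end{lemma}

\begin{proof}
We begin with a general observation. Suppose that
\[
0\to G\otimes\cO\to F\otimes\cL\to\cE\to0
\]
is exact, with $F$ and $G$ free $R$-modules. Let $\partial'$ be its connecting map, and let $\cZ\subset H^0(\cE)$ contain the image of $F\otimes\cV$. The long exact sequence gives
\begin{align*}
\ell\bigl(H^0(\cE)/\cZ\bigr)&\leq\rk F\cdot\ell\bigl(H^0(\cL)/\cV\bigr)+\ell\bigl(\partial'H^0(\cE)/\partial'\cZ\bigr),\\
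\ell\bigl(G\otimes\cH/\partial'H^0(\cE)\bigr)&=\rk F\cdot h^1(\cL)-h^1(\cE).
\end{align*}
Hence
\begin{equation}\label{obs}
\df\cZ\leq\rk F\cdot\Delta+\ell\bigl(G\otimes\cH/\partial'\cZ\bigr).
\end{equation}

{\it Case I: $q=2$.} Put $k=r-1-p$, so that $k\geq g$. Consider two subbundles of $\Lambda^{p+1}\cV\otimes\cL$: the kernel $\mathcal A$ of the map to $\Lambda^{p+1}\cW\otimes\cL$, and the kernel $\mathcal B=\cE_{p+1,1}$ of the map to $\cE_{p,2}$. By (\ref{pencilp}), their sum is the whole bundle and their intersection is $\Lambda^p\cW\otimes\cO$. We get two exact sequences
\begin{gather*}
0\to\Lambda^p\cW\otimes\cO\to\mathcal A\to\cE_{p,2}\to0,\\
0\to\Lambda^p\cW\otimes\cO\to\mathcal B\to\Lambda^{p+1}\cW\otimes\cL\to0.
\end{gather*}
A global section of $\Lambda^{p+1}\cV\otimes\cL$ is locally the sum of a section of $\mathcal A$ and a section of $\mathcal B$. So its images under the two connecting maps are opposite.

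The isomorphism $\Lambda^{p+1}\cM\otimes\cL\cong\Lambda^k\cQ$ identifies the second sequence with (\ref{Qk}). Therefore, for the first sequence, the cokernel of $\partial':\cZ_{p,2}\to\Lambda^p\cW\otimes\cH$ is $N_k$. We have $\mathcal A=F\otimes\cL$ with $\rk F=\binom{r-1}p+\binom rp$, and $b=\binom{r-1}{p}=\binom{r-1}{k}$. Now (\ref{obs}) and Lemma \ref{monotone} give (\ref{defbound}).

{\it Case II: $q\geq3$.} For $s\geq2$ let $\cR_s=\Sym^{s-2}U\cdot\cZ_{0,2}\subset H^0(\cL^s)$. It lies in the image of $\Sym^s\cV$, and it contains the image of $\Sym^{s-1}U\otimes\cV$. Consider the exact sequence
\[
0\to\Sym^{s-2}U\otimes\cO\to\Sym^{s-1}U\otimes\cL\to\cL^s\to0.
\]
For $s=2$ it is the first sequence of Case I with $p=0$. The sequence for $s=2$, tensored with $\Sym^{s-2}U$, maps to the sequence for $s$, and this map is the identity on the left. So the cokernel of $\partial'$ on $\cR_s$ is $\Sym^{s-2}U\otimes N_{r-1}$. By (\ref{obs}) and Lemma \ref{monotone},
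\[
\df\cR_s\leq s\Delta+(s-1)\eta.
\]

Now use (\ref{pencilp}). Let $f\in\cR_{q-1}$. For $\xi\in\Lambda^{p-1}\cV$, the Koszul differential of $v\wedge v'\wedge\xi\otimes f$ is the section $\pm\bar\xi\otimes f$ of the subbundle. For $u\in U$ and $\xi\in\Lambda^p\cV$, the differential of $u\wedge\xi\otimes f$ maps to $\bar\xi\otimes uf$ in the quotient. Thus $\cZ_{p,q}$ contains $\Lambda^{p-1}\cW\otimes\cR_{q-1}$, and its image in the quotient contains $\Lambda^p\cW\otimes\cR_q$. The long exact sequence gives
\[
\df\cZ_{p,q}\leq\binom{r-1}{p-1}\df\cR_{q-1}+\binom{r-1}{p}\df\cR_q.
\]
Since $(q-2)\binom{r-1}{p-1}+(q-1)\binom{r-1}p=b$, this proves (\ref{defbound}).

The last assertion follows from Lemma \ref{euler}.
\end{proof}

\section{Bounding the length of $N_g$}\label{bounding}

Our goal is now to show that $\eta\leq\theta\Ch$. Write
\[
K=\binom{r-1}{g-1},\qquad \gamma=\frac{g-1}{d-2g+1},
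\]
so that $\binom{r-1}{g-2}=\gamma K$ and $\binom{r}{g-1}=(1+\gamma)K$.

By (\ref{Qk}), the cokernel of $\Lambda^{g-1}\cW^\vee\otimes H^0(\cL)\to\Lambda^g\cW^\vee\otimes\cH$ has length $h^1(\Lambda^g\cQ)-Kh^1(\cL)$. Replacing $H^0(\cL)$ by $\cV$ increases this by at most $K\ell(H^0(\cL)/\cV)$. Thus
\begin{equation}\label{Ng}
\ell(N_g)\leq K\Delta+h^1(\Lambda^g\cQ).
\end{equation}

\subsection{The key observation}
A section $y$ of $\cX\to\operatorname{Spec}R$ determines two elements, each up to a unit. The first is the surjective functional $\epsilon_y\in\cV^\vee$ given by $\cV\to\cL|_y\cong R$. The second is the image $\tau_y\in\cH$ of a generator of $\cO(y)|_y$ under the connecting map of $0\to\cO\to\cO(y)\to\cO(y)|_y\to0$.

\begin{lemma}\label{square}
Let $y_1,\ldots,y_n$ be sections. Let $f$ be the colength in $\cV^\vee$ of the span of the $\epsilon_{y_i}$. For $I\subset\{1,\ldots,n\}$ with $|I|=g$, let $f_I$ be the colength in $\cH$ of the span of the $\tau_{y_i}$ with $i\in I$. If all these numbers are finite, then
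\[
h^1(\Lambda^g\cQ)\leq Kf+\sum_If_I.
\]
\end{lemma}

\begin{proof}
The surjection $\Lambda^g\cV^\vee\otimes\cO\to\Lambda^g\cQ$ gives a surjection $\Lambda^g\cV^\vee\otimes\cH\to H^1(\Lambda^g\cQ)$. An element $\xi\in\epsilon_y\wedge\Lambda^{g-1}\cV^\vee$ vanishes in $\Lambda^g\cQ|_y$. By naturality of connecting maps, $\xi\otimes\tau_y$ then vanishes in $H^1(\Lambda^g\cQ)$. So $H^1(\Lambda^g\cQ)$ is a quotient of the cokernel of
\[
\Phi:\bigoplus_{i=1}^n\epsilon_{y_i}\wedge\Lambda^{g-1}\cV^\vee\to\Lambda^g\cV^\vee\otimes\cH,
\qquad(\xi_i)\mapsto\sum\xi_i\otimes\tau_{y_i}.
\]
The two sides have the same rank, $n\binom r{g-1}=g\binom ng$. It remains to compute the order of $\det\Phi$.

Replace $\cV^\vee$ on both sides by the submodule with basis $\epsilon_{y_1},\ldots,\epsilon_{y_n}$. The map becomes block diagonal, with one $g\times g$ block for each $I$, and its determinant has order $\sum f_I$. The new target has colength $g\binom r{g-1}f$ in the old one. Since $\epsilon_y\wedge\Lambda^{g-1}\cV^\vee\cong\Lambda^{g-1}(\cV^\vee/R\epsilon_y)$, the new source has colength $n\binom{r-1}{g-2}f$ in the old one. Therefore
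\[
\ord\det\Phi=\sum_If_I+\bigl(g(1+\gamma)-n\gamma\bigr)Kf=\sum_If_I+Kf,
\]
because $(n-g)\gamma=g-1$.
\end{proof}

\subsection{The sections we use}\label{sections}
Suppose given integers $m_{P,j}\geq0$ such that
\begin{equation}\label{mconditions}
m_{P,j}\geq m_{P,j+1},\qquad m_{P,j}\leq T_{P,j},\qquad\sum_Pm_{P,1}\leq d-2g+1.
\end{equation}
They will be chosen in Section \ref{depths}.

A section of \emph{depth} $c\geq1$ at $P$ is one given by $z=ut^c$ with $u\in\Bbbk^*$. At each $P$ we take $m_{P,1}$ such sections, of which exactly $m_{P,j}$ have depth at least $j$. We bring the total number up to $n$ by adding constant sections at general points of $C$, and assign these depth $0$. Finally we take the constants $u$ to be general. Write $P_i\in C$ for the reduction of $y_i$, and $c_i$ for its depth.

The order of the sections matters. At each $P$, list them by decreasing depth, and attach to each the sum of its own depth and all later depths in that list. Merge the lists so that these sums decrease weakly, and put the sections of depth $0$ last. Then the numbers
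\[
\sigma_i=\sum_{i'\geq i,\ P_{i'}=P_i}c_{i'}
\]
decrease weakly, and
\begin{equation}\label{counts}
\begin{gathered}
\sum_ic_i=\sum m,\qquad \sum_{i<i',\ P_i=P_{i'}}c_{i'}=\sum\binom m2,\\
\sum_i\sigma_i=\sum\binom{m+1}2,\qquad \sigma_1=\max_P\sum_jm_{P,j}.
\end{gathered}
\end{equation}
If there are no base points, all of these quantities are $0$.

\begin{lemma}\label{vandermonde}
For these sections, $f=\rho-\sum mT+\sum\binom m2$.
\end{lemma}

\begin{proof}
Subtracting the $P_i$ of positive depth from $L$ leaves a line bundle of degree at least $2g-1$, which is nonspecial. The remaining $P_i$ are general, so $H^0(L(-\sum P_i))=0$. Hence $V\otimes R\to H^0(L|_Y)$ is an isomorphism, where $Y=\sum y_i$ is regarded as a divisor on $C_R$. By Vandermonde's formula, $\cO_Y$ has colength $\sum\binom m2$ in $\bigoplus\cO_{y_i}$.

So $\cV$ has colength $\rho+\sum\binom m2$ in $\bigoplus L|_{y_i}$. A section of depth $c\geq1$ at $P$ meets the special fibre of $\cX$ only in $E_{P,c}$. Therefore $\bigoplus\cL|_{y_i}$ has colength $\sum_iD\cdot y_i=\sum mT$ in $\bigoplus L|_{y_i}$. The number $f$ is the difference of these two colengths.
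\end{proof}

\subsection{Using Clifford's theorem}
\begin{lemma}\label{clifford}
For these sections,
\[
\sum_If_I\leq K\Bigl(\sum m+\gamma\sum m(m+1)-\gamma\sigma_1\Bigr).
\]
\end{lemma}

{\it Idea of proof.} Impose the points of $I$ on the canonical system one at a time. By Clifford's theorem, the number of unassigned base points never exceeds the number of points imposed so far. An unassigned base point matters only when a later point of $I$ lands on it, and our ordering limits how much this can cost.

\begin{proof}
On $\cX$, a section $y$ of depth $c\geq 1$ has the local equation $z/t^c-u$. By the residue formula, $\tau_y$ is $t^c$ times evaluation of differentials at $y$. Let $\omega_1,\ldots,\omega_g$ be a basis of $H^0(C,\omega)$, written in local parameters on $C$. Then
\[
f_I=\sum_{i\in I}c_i+\ord\det\bigl(\omega_l(y_i)\bigr)_{1\leq l\leq g,\ i\in I}.
\]

For each set $J$ of at most $g-1$ indices we define a subspace $\Omega_J\subset H^0(\omega)$ of dimension $g-|J|$, and let $B_J$ be its base divisor. Put $\Omega_\emptyset=H^0(\omega)$. If $i$ is larger than all elements of $J$, let $\Omega_{J\cup\{i\}}$ consist of the forms in $\Omega_J$ which vanish at $P_i$ to order greater than $B_J(P_i)$, the multiplicity of $P_i$ in $B_J$. Then $B_{J\cup\{i\}}\geq B_J+P_i$. So the divisors
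\[
X_J=B_J-\sum_{i\in J}P_i
\]
start from $X_\emptyset=0$ and can only grow as larger indices are added. Since $h^0(\omega(-B_J))\geq g-|J|$, Clifford's theorem gives $\deg B_J\leq2|J|$. That is,
\begin{equation}\label{degX}
\deg X_J\leq|J|.
\end{equation}

Fix $I$, and for $i\in I$ put $J(i)=\{i'\in I:i'<i\}$ and $\nu_i=B_{J(i)}(P_i)$. If $c_i=0$, then $P_i$ is general and $\nu_i=0$. Expand $\det(\omega_l(z_i))$ as a power series in independent local parameters $z_i$ at the points $P_i$. The coefficient of $\prod z_i^{\nu_i}$ is nonzero: in a basis adapted to the flag $\Omega_{J(i)}$, it is a triangular determinant with nonzero diagonal. The constants $u$ are general, so this term cannot cancel when we substitute the sections $y_i$. Thus
\[
f_I\leq\sum_{i\in I}c_i(1+\nu_i)
=\sum_{i\in I}c_i+\sum_{\substack{i<i'\text{ in }I\\ P_i=P_{i'}}}c_{i'}+\sum_{i\in I}c_iX_{J(i)}(P_i).
\]
Sum over $I$. By (\ref{counts}), the first two terms contribute $(1+\gamma)K\sum m$ and $\gamma K\sum\binom m2$. Let $\Sigma$ be the contribution of the third.

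Write $X^i=X_{I\cap[1,i]}$ if $|I\cap[1,i]|<g$, and $X^i=X^{i-1}$ otherwise. The divisor $X^i-X^{i-1}$ is effective and depends only on $I\cap[1,i]$. We have
\[
\Sigma=\sum_I\ \sum_{i<i'}\mathbf 1_{i'\in I}\;c_{i'}\,(X^i-X^{i-1})(P_{i'}).
\]
For fixed $i<i'$, exchanging the indices $i'$ and $n$ permutes the sets $I$ and preserves $I\cap[1,i]$. So we may replace $\mathbf 1_{i'\in I}$ by $\mathbf 1_{n\in I}$. At any one point of $C$, the depths $c_{i'}$ with $i'>i$ add up to at most $\sigma_{i+1}$. Hence
\[
\Sigma\leq\sum_{I\ni n}\ \sum_{i<n}\sigma_{i+1}\deg(X^i-X^{i-1})
\leq\sum_{I\ni n}\ \sum_{i<n}\sigma_{i+1}\mathbf 1_{i\in I}.
\]
The second inequality is summation by parts; it uses (\ref{degX}) and the fact that the $\sigma_i$ decrease. The right side equals
\[
\binom{n-2}{g-2}\sum_{i\geq2}\sigma_i=\gamma K\Bigl(\sum\binom{m+1}2-\sigma_1\Bigr).
\]
Adding the three contributions proves the lemma.
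\end{proof}

Combine Lemmas \ref{square}, \ref{vandermonde} and \ref{clifford}, using the identity $\binom m2+m-mT=\binom{T-m}2-\binom T2$. The result is
\begin{equation}\label{h1bound}
\frac{h^1(\Lambda^g\cQ)}{K}\leq\rho-\sum\binom T2+\sum\Bigl(\binom{T-m}2+\gamma m(m+1)\Bigr)-\gamma\sigma_1.
\end{equation}

\section{Choosing the depths}\label{depths}

What remains is a problem about integers. We will take $m_{P,j}$ close to a fixed fraction of $T_{P,j}$. The example of Section \ref{example} leaves no room for error, so the rounding has to be done with care.

\begin{lemma}\label{rounding}
There are integers $m_{P,j}$ satisfying (\ref{mconditions}) such that
\[
\sum\Bigl(\binom{T-m}2+\gamma m(m+1)\Bigr)-\gamma\max_P\sum_jm_{P,j}\ \leq\ \frac{g-1}{d}\sum T^2.
\]
\end{lemma}

\begin{proof}
We may assume that there is a base point. Put $\beta=(d-2g+1)/(d-1)$ and $\alpha=1-\beta$, so that $\gamma=\alpha/(2\beta)$. For an integer $T\geq0$, let $\varphi$ be the fractional part of $\beta T$, let $\psi=1-\varphi$, and define
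\begin{gather*}
A(T)=\varphi\psi,\qquad H(T)=\frac{\alpha\beta T^2}{d}-A(T),\\
G(T)=\alpha\lfloor\beta T\rfloor+\max(0,\alpha-2\psi).
\end{gather*}
The function $G$ is nonnegative and weakly increasing. The function $A$ is subadditive, being an increasing concave function of the distance from $\beta T$ to $\mathbb Z$ which vanishes at $0$. Also $A(1)=\alpha\beta$.

{\it Step 1: the choice.} Pick a base point $P_0$ which maximizes $\sum_jG(T_{P,j})$. Put
\[
m_{P,j}=\lfloor\beta T_{P,j}\rfloor\quad(P\neq P_0),\qquad
m_{P_0,j}=\lfloor\beta T_{P_0,j}+\alpha/2\rfloor.
\]
By (\ref{sumT}), $\sum_Pm_{P,1}\leq\beta d+\alpha/2<d-2g+2$. So (\ref{mconditions}) holds. We have the identities
\begin{gather*}
2\beta\Bigl(\binom{T-m}2+\gamma m(m+1)\Bigr)=\alpha\beta T^2+(m-\beta T)(m-\beta T+1),\\
2\beta\,\frac{g-1}{d}=\alpha\beta\Bigl(1-\frac1d\Bigr).
\end{gather*}
In the desired inequality, replace the maximum by its term for $P_0$, subtract the right side from the left, and multiply by $2\beta$. A pair $(P,j)$ with $P\neq P_0$ contributes $H(T)$. A pair $(P_0,j)$ contributes $H(T)-\alpha\lfloor\beta T\rfloor$ if $m=\lfloor\beta T\rfloor$. If instead $m=\lfloor\beta T\rfloor+1$, which happens exactly when $2\psi\leq\alpha$, there is an additional term $2\psi-\alpha$. In both cases the contribution is $H(T)-G(T)$. So it suffices to prove
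\begin{equation}\label{HG}
\sum_{P,j}H(T_{P,j})\leq\max_P\sum_jG(T_{P,j}).
\end{equation}

{\it Step 2: three estimates.} Let $0\leq T\leq d$ and $x=T/d$. We claim that
\begin{align}
H(T)&\leq xG(T)+(2x-1)A(T),\label{est1}\\
H(T)&\leq xG(T)+(2x-1)A(d-T)&&\text{if }x>1/2,\label{est2}\\
G(T)&\geq\alpha\beta(2T-d)&&\text{if }T<d.\label{est3}
\end{align}
Put $B=\alpha\beta T-A(T)-G(T)$. Direct substitution gives
\[
B=\min\bigl(\varphi(\varphi-\beta),\ \psi(\psi+\beta)\bigr),\qquad
H(T)-xG(T)=xB-(1-x)A(T).
\]
Averaging the two terms of the minimum with weights $\psi$ and $\varphi$ shows that $B\leq A(T)$. This proves (\ref{est1}), and also shows that $H(T)-xG(T)\leq(2x-1)B$.

If $\varphi<\beta$, then $B\leq0$. If $\varphi\geq\beta$, averaging with weights $\psi+\beta$ and $\varphi-\beta$ gives $B\leq(\varphi-\beta)(\psi+\beta)=A(T-1)$. Since $\beta(d-1)$ is an integer, $A(T-1)=A(d-T)$. This proves (\ref{est2}).

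Estimate (\ref{est3}) is clear if $\varphi=0$. Otherwise $\psi\leq\beta(d-1-T)$, again because $\beta(d-1)$ is an integer. Using $\max(0,\alpha-2\psi)\geq\alpha(\alpha-2\psi)$, we get
\[
G(T)\geq\alpha(\beta T-\beta-\psi)\geq\alpha\beta(2T-d).
\]

{\it Step 3: if $T_1+\cdots+T_s\leq d$ and every $H(T_i)$ is positive, then every $G(T_i)$ is positive and $\sum_iH(T_i)/G(T_i)\leq1$.}

Write $x_i=T_i/d$. If every $x_i\leq1/2$, the claim follows from (\ref{est1}). If some $T_i=d$, then $s=1$ and it follows from (\ref{est2}). So suppose that $1/2<x_1<1$, and put $j=d-\sum T_i$. By subadditivity, $A(d-T_1)\leq j\alpha\beta+\sum_{i\geq2}A(T_i)$. Then (\ref{est2}) and (\ref{est3}) give
\[
\frac{H(T_1)}{G(T_1)}\leq x_1+\frac jd+\frac{2x_1-1}{G(T_1)}\sum_{i\geq2}A(T_i).
\]
For $i\geq2$ we have $1-2x_i\geq2x_1-1>0$. By (\ref{est1}) and monotonicity, $0<G(T_i)\leq G(T_1)$, and
\[
\frac{H(T_i)}{G(T_i)}\leq x_i-\frac{2x_1-1}{G(T_1)}A(T_i).
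\]
The right sides add up to $1$.

{\it Step 4: conclusion.} Let $w_P$ be the largest value of $H(T_{P,j})/G(T_{P,j})$ over those $j$ with $H(T_{P,j})>0$, and let $w_P=0$ if there is no such $j$. By (\ref{sumT}) and Step 3, $\sum w_P\leq1$. Since $H(T_{P,j})\leq w_PG(T_{P,j})$ for all $P$ and $j$, inequality (\ref{HG}) follows.
\end{proof}

\begin{corollary}\label{eta}
We have $\eta\leq\theta\Ch$.
\end{corollary}

\begin{proof}
Combine (\ref{Ng}), (\ref{h1bound}), Lemma \ref{rounding} and the formula for $\Delta$ in Lemma \ref{euler}. Using (\ref{eI}), we find
\[
\frac{\ell(N_g)}{K}\leq2\rho-\sum\binom{T+1}2-\sum\binom T2+\frac{g-1}d\sum T^2
=2\rho-\frac nd\,e(\cI)=\frac nd\,\Ch.
\]
Finally, $K\big/\binom{r-1}g=g/(d-2g)$.
\end{proof}

\section{GIT stability of syzygy points}\label{together}

\subsection{The stability theorem}

\begin{theorem}\label{main}
Let $g\geq2$ and $d\geq2g+1$. Let $(p,q)$ be admissible, and define $a$, $b$ and $\theta$ by (\ref{ab}).
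\begin{enumerate}
\item For every smooth curve $C$ of genus $g$, every line bundle $L$ of degree $d$ on $C$, and every 1-PS $\lambda$ of $SL(H^0(C,L))$,
\[
\mu_{p,q}(\lambda)\geq(a-\theta b)\,\Ch(\lambda).
\]
Equality holds in the example of Section \ref{example}.
\item The $(p,q)$-syzygy points of all such pairs $(C,L)$ are stable if and only if $a>\theta b$. They are all semistable if and only if $a\geq\theta b$.
\item In particular, for $0\leq p\leq d-2g-1$, the space of linear syzygies $K_{p+1,1}(C,L)$ is stable for all such $(C,L)$ if and only if
\[
(d-2g-1-p)\,d\,(d-2g)>g^3-g.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Lemma \ref{reduction}, Corollary \ref{eta} and Lemma \ref{sharp}. Part (2) follows from (1), because $\Ch(\lambda)>0$ by Theorem \ref{mumford}.

For (3), put $k=r-1-p$. When $q=2$ we have $a/b=k/(r-1)$. Since $d(d-2g)=r^2-g^2$, the condition $a>\theta b$ says that $k(r^2-g^2)>g(r^2-1)$. This is the same as $(k-g)(r^2-g^2)>g^3-g$.
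\end{proof}

For example, suppose that $d\geq3g$. Then $\theta<1$, while $a\geq b$ whenever $q\geq3$. So all syzygy points with $q\geq3$ are stable. Those with $q=2$ are stable at least for $p\leq d-\frac73g-1$.

\subsection{Application to the moduli space of curves}
Take $L=\omega^\nu$ with $\nu\geq2$, and assume that $d=\nu(2g-2)\geq2g+1$. We first compute the class of the linearization, by the method of \cite{CH} and \cite{Fed}.

On the stack of irreducible stable curves, let $\lambda_1$ be the Hodge class, $\delta_0$ the boundary class, and $\kappa=12\lambda_1-\delta_0$. The bundle $E_s$ with fibre $H^0(\omega^{s\nu})$ has first Chern class $\lambda_1+\binom{s\nu}2\kappa$ \cite[Theorem 5.10]{Mum}. Therefore
\[
c_1(E_s)-\frac{s\rk E_s}{n}\,c_1(E_1)=\binom s2\frac{\nu^2\kappa-4\nu\lambda_1}{2\nu-1}-(s-1)\lambda_1.
\]
By the Koszul complex and (\ref{sums}), the normalized determinant of $Z_{p,q}$ has class $a(\nu^2\kappa-4\nu\lambda_1)/(2\nu-1)-b\lambda_1$. This is a positive multiple of $\mathsf s\lambda_1-\delta_0$, where the \emph{slope} is
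\[
\mathsf s=12-\frac4\nu-\frac{(2\nu-1)\,b}{\nu^2a}.
\]

\begin{corollary}\label{moduli}
All smooth $\nu$-canonical curves of genus $g$ have stable $(p,q)$-syzygy point if and only if $\mathsf s>8+4/g$.

Suppose that this holds with $q=2$, and let $Y$ be the GIT quotient of the closure of the locus of these syzygy points. Then there is an injective morphism $M_g\to Y$ with dense image. In characteristic $0$, the variety $Y$ is thus a projective birational model of $M_g$.
\end{corollary}

\begin{proof}
One checks that $(2\nu-1)/(\nu^2\theta)=4-4/g-4/\nu$. So $a>\theta b$ is equivalent to $\mathsf s>8+4/g$.

Distinct stable orbits have distinct images in $Y$. It therefore remains to show that $K_{p+1,1}\subset\Lambda^pV\otimes\Sym^2V$ determines the embedded curve. By (\ref{linear}) we have $d\geq2g+2+p$. So by Green's theorem the ideal of $C$ is generated by quadrics, and for $1\leq i\leq p+1$ the term $F_i$ of its minimal resolution is generated by $K_{i,1}$.

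The coordinate ring of $C$ is Cohen--Macaulay, so the dual complex is again a minimal resolution. In particular, no minimal generator of $F_i^\vee$ maps to zero for $i\leq p$. This says that the contractions $K_{i+1,1}\otimes V^\vee\to K_{i,1}$ are surjective for $1\leq i\leq p$. Hence the quadrics containing $C$ are spanned by the $p$-fold contractions of $K_{p+1,1}$.
\end{proof}

For Hilbert points we have $b/a=2/q$, so their slopes are at least $37/4$ when $\nu\geq2$. The Hilbert points of canonical curves have slopes $8+\frac4g-\frac{2(g-1)}{gq}$. For $g\geq4$ this leaves the gap $(8+4/g,\,37/4)$. Now take $\nu=q=2$. By Corollary \ref{moduli}, every smooth bicanonical curve has a stable $(p,2)$-syzygy point exactly when
\[
p<\frac{(3g-5)(5g-16)}{8g-16},\qquad\text{and the slope is}\qquad
\mathsf s=10-\frac{3(3g-5)}{4(3g-5-p)}.
\]
These slopes descend through the whole gap, in steps of length less than $9/(4g)$.

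\section{Additional remarks}\label{remarks}

\subsection{Weighted marked points}
Theorem \ref{main}(1) holds for each 1-PS separately, so the weights of marked points may be added to both sides. Suppose that $a>\theta b$, and that the Chow point of $C$ together with points $x_1,\ldots,x_s\in C$ is stable for the linearization $(1,w_1,\ldots,w_s)$. Stability of this kind is the subject of \cite{Sw} and \cite{LW}. Then the $(p,q)$-syzygy point together with the same marked points is stable for the linearization $(1,(a-\theta b)w_1,\ldots,(a-\theta b)w_s)$.

\subsection{The worst 1-PS}
Swinarski \cite[Section 8.1]{Sw} suggests as a test case the 1-PS whose filtration is by order of vanishing at a single point, with linearly decreasing weights. Theorem \ref{main} bears out a version of this suggestion. Among all smooth curves and all 1-PS, the ratio $\mu_{p,q}/\Ch$ attains its minimum for weights linear in the order of vanishing at a hyperelliptic Weierstrass point. The same 1-PS is extremal for every $(p,q)$.

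\subsection{What is not proved here}
The argument needs $d\geq2g+1$, so it does not apply to canonical curves. Below the threshold, it does not say which individual curves remain stable. Finally, I have not described the boundary points of the quotients in Corollary \ref{moduli}, and I do not claim that these quotients are the log canonical models of $\overline M_g$ with the same slopes.

\end{document}
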